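\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\BH}{\mathbb H}
\newcommand{\BR}{\mathbb R}
\newcommand{\BS}{\mathbb S}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BFB}{\mathbf B}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\st}{\mathsf t}
\newcommand{\CE}{\mathcal E}
\newcommand{\CX}{\mathcal X}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Aut}{Aut}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Geodesics of given commutator length]{A power saving in the count of geodesics of given commutator length}
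\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a hyperbolic orbifold of finite volume and dimension $n\ge2$. We prove that the number of closed geodesics in $M$ of commutator length $g$ and length at most $L$ is a polynomial of degree $6g-4$ times $e^{(n-1)L/2}$, up to an exponentially smaller error. We compute the first two coefficients for all manifolds, and determine the orbifolds for which the same formula holds. The leading term was known for closed surfaces, by work of Erlandsson and Souto.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a lattice in the isometry group of $\BH^n$, where $n\ge2$, and set $M=\Gamma\backslash\BH^n$ and $h=n-1$. We allow torsion, cusps and orientation reversing elements. A \emph{closed geodesic} in $M$ is the conjugacy class of a loxodromic element $\gamma\in\Gamma$, and its length $\ell(\gamma)$ is the translation length.

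Huber \cite{Hu} showed that a closed hyperbolic surface has about $e^L/L$ closed geodesics of length at most $L$. The homologically trivial ones were counted by Katsuda--Sunada \cite{KS} and Phillips--Sarnak \cite{PS}. They can be sorted further by their \emph{commutator length} $\cl(\gamma)$, the least number of commutators in $\Gamma$ with product $\gamma$. For fixed $g\ge1$ we study the set
$$\BFB_g(L)=\{\gamma\text{ closed geodesic with }\ell(\gamma)\le L\text{ and }\cl(\gamma)=g\}.$$
Erlandsson and Souto \cite{ES} proved that if $M$ is a closed surface, then
\begin{equation}\label{eq:ES}
|\BFB_g(L)|\sim\frac{2}{12^g\, g!\,(3g-2)!\,\vol(T^1M)^{2g-1}}\, L^{6g-4}e^{L/2}.
\end{equation}
They expect a relative error of order $1/L$, and they leave open the cases of cusps, orbifolds and higher dimension \cite[Sections 1 and 9]{ES}. Recently Chakraborty, Choi and Nag \cite{CCN} found the order of growth, up to multiplicative constants, in every non-elementary hyperbolic group; this covers compact $M$. For free groups with the standard word metric they found the leading term, extending Park's result \cite{Pa} for $g=1$, and they ask for such asymptotics for general actions \cite[Question 1.1]{CCN}.

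Our main result is a complete expansion with a power saving, valid for every lattice.

\begin{theorem}\label{thm:main}
Let $M$ be a finite volume hyperbolic $n$-orbifold and let $g\ge1$. There are $\delta>0$ and a polynomial $P$ of degree $6g-4$ such that
$$|\BFB_g(L)|=P(L)\,e^{hL/2}+O\big(e^{(h/2-\delta)L}\big)$$
as $L\to\infty$.
\end{theorem}

To describe $P$, let $\omega_k$ be the volume of the unit $k$-sphere, so that $\omega_0=2$ and $\vol(T^1M)=\omega_{n-1}\vol(M)$. Set
$$A_g=\frac{2}{(n-1)\,12^g\, g!\,(3g-2)!}\left(\frac{2^{n-4}\,\omega_{n-2}^2}{\vol(T^1M)}\right)^{2g-1}.$$
For $n=2$ this is the constant in \eqref{eq:ES}. A \emph{cuspidal axis} is a geodesic line in $\BH^n$ which ends at a parabolic fixed point and is the whole fixed point set of an element of $\Gamma$. There is none if $M$ is a manifold, if $M$ is compact, or if $M$ is an orientable $2$-orbifold.

\begin{theorem}\label{thm:coeff}
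If $\Gamma$ has no cuspidal axis, then
$$P(L)=A_g\left(L^{6g-4}-\frac{12g-8}{n-1}\,L^{6g-5}\right)+O(L^{6g-6}).$$
If $\Gamma$ has a cuspidal axis, then the leading coefficient of $P$ is strictly larger than $A_g$.
\end{theorem}

In particular the order of the error predicted in \cite{ES} is correct and sharp.

\begin{corollary}
Formula \eqref{eq:ES} holds for every hyperbolic surface and every orientable hyperbolic $2$-orbifold of finite area. The ratio of its left side to its right side is $1-(12g-8)/L+O(L^{-2})$.
\end{corollary}

On the other hand, the constant $A_g$ is wrong for $\mathrm{PGL}_2(\BZ)$ and $\mathrm{PSL}_2(\BZ[i])$. The reason is related to the extra logarithmic factors in the count of ambiguous geodesics \cite{Sa,PP}.

Here is an outline of the proof. We share with \cite{ES} the starting point: a geodesic of commutator length $g$ runs twice along the edges of a fat graph, and long edges can be counted with a lattice point theorem. In \cite{ES} the graphs with short edges and the geodesics with several fillings are discarded. We have to keep them, since we can only afford to lose exponentially few geodesics.

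We therefore write geodesics as values of \emph{templates}. These are quadratic words with coefficients in $\Gamma$, in the tradition of Wicks forms \cite{Wi,Cu,Ol,DF}, with extra letters for certain cusp excursions. We spread the unit mass of each geodesic over all its efficient presentations by templates. A small cancellation argument shows that almost always these presentations differ by formal changes of variables. The weight of a presentation is then, up to a tiny error, a function of its short letters and of the directions of its long letters. Summing over the long letters produces a polynomial times $e^{hL/2}$.

\subsection*{Section-by-section summary}
Section \ref{sec:lattice} collects the lattice point estimates. In Section \ref{sec:templates} we define templates and show that almost every geodesic has an efficient presentation. In Section \ref{sec:generic} we compare different presentations of one geodesic. We prove the expansion in Section \ref{sec:main} and Theorem \ref{thm:coeff} in Section \ref{sec:coeff}. Section \ref{sec:comments} lists what remains open.

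\subsection*{Notation}
The lattice $\Gamma$ and the integer $g$ are fixed. The letters $C$ and $\kappa$ denote large and small positive constants which may change from line to line. They depend on $\Gamma$ and $g$, as do the constants in $O(\cdot)$. We write
$$\CE(s)\quad\text{for any quantity which is}\quad O\big(L^Ce^{hL/2-s}\big).$$
We use the hyperboloid model, with $\cosh d(p,q)=\langle p,q\rangle$, so isometries are matrices. Fix $o\in\BH^n$ and put $|x|=d(o,xo)$. The sphere at infinity is the set $\BS$ of null vectors $\xi$ with $\langle o,\xi\rangle=1$, and $d\xi$ is its round probability measure. We write $[\xi,\eta]=\frac12\langle\xi,\eta\rangle$. For $\xi,\eta\in\BS$ this equals $\cosh^{-2}d$, where $d$ is the distance from $o$ to the geodesic $\xi\eta$.

\section{Lattice points}\label{sec:lattice}

In this section we fix notation for the cusps and state the counting results we use.

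\subsection*{Cusps}
For each cusp choose an open horoball $B_j$, with center $\zeta_j\in\BS$ and stabilizer $\Gamma_j$. From now on a \emph{horoball} is a $\Gamma$-translate of some $B_j$. We arrange that the horoballs miss $o$ and are pairwise far apart; the required distance depends only on $g$ and appears in the proof of Proposition \ref{prop:exist}. The complement of the horoballs is within bounded distance of $\Gamma o$.

The group $\Gamma_j$ acts on horospheres as a crystallographic group. Let $\Lambda_j^0\cong\BZ^h$ be its translation subgroup, let $N_j=[\Gamma_j:\Lambda_j^0]$, and set $\Lambda_j=N_j\Lambda_j^0$. This is a normal subgroup of $\Gamma_j$. An element $\lambda\in\Lambda_j$ translates the horosphere through $o$ by $2\sinh(|\lambda|/2)$. We will repeatedly use the bounds
\begin{equation}\label{eq:crude}
\#\{x\in\Gamma:|x|\le r\}=O(e^{hr}),\qquad \#\{\lambda\in\Lambda_j:|\lambda|\le r\}=O(e^{hr/2}).
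\end{equation}
Only $O(e^{(h-1)r/2})$ of these $\lambda$ lie within bounded distance of any given affine hyperplane.

\subsection*{Ideal elements}
An \emph{ideal element} is a rank one matrix $x=e^r\xi\,[\eta,\cdot\,]$ with $r\in\BR$ and $\xi,\eta\in\BS$. Its length is $|x|=r$, its \emph{directions} are $x^+=\xi$ and $x^-=\eta$, and $x^{-1}$ stands for its adjoint $e^r\eta\,[\xi,\cdot\,]$. Isometries act on both sides on the set $\Omega$ of ideal elements, and
\begin{equation}\label{eq:axb}
|axb|=|x|+\log\langle o,ax^+\rangle+\log\langle x^-,bo\rangle .
\end{equation}
These actions preserve the measure
$$d\mu=\beta\,e^{hr}\,dr\,d\xi\,d\eta,\qquad \beta=\frac{\omega_h}{2^h\vol(M)},$$
because $e^{hr}dr\,d\xi$ is the invariant measure on the light cone. For $x\in\Gamma$ with $|x|>0$, let $\hat x\in\Omega$ have length $|x|$ and directions pointing from $o$ to $xo$ and to $x^{-1}o$.

Let $\Omega_j$ be the set of ideal elements with both directions equal to $\zeta_j$. The group $\Gamma_j$ acts trivially on it from both sides. When $\lambda$ is regarded as an element of $\Lambda_j$, we let $\hat\lambda$ be the element of $\Omega_j$ of length $|\lambda|$.

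In both cases $x$ and $\hat x$ have operator norm $e^{|x|}$, and $x-\hat x=O(e^{|x|/2})$. This follows from the Cartan decomposition and from the matrix of a unipotent element. Now take a product of boundedly many factors from $\Gamma\cup\Omega$ whose lengths add up to $s$. If we replace some factors $x$ with $|x|\ge T$ by $\hat x$, then
\begin{equation}\label{eq:replace}
\text{the product changes by }O(e^{s-T/2}).
\end{equation}
This controls lengths, since every isometry satisfies $e^{\ell(x)}=\tr x+O(1)$ and $e^{|x|}=2\langle o,xo\rangle+O(1)$.

Our only analytic input is a theorem of Gorodnik and Nevo \cite[Theorem 7.2]{GN}; see \cite[Theorem 2.22]{DL} for this formulation. Write $\|f\|$ for the sum of the sup norm and the Lipschitz constant. If $\Gamma$ preserves orientation, then for Lipschitz $f$ on $\BS\times\BS$ we have
\begin{equation}\label{eq:GN}
\sum_{x\in\Gamma,\ 0<|x|\le r}f(\hat x^+,\hat x^-)=\frac\beta h\,e^{hr}\int f\,d\xi\,d\eta+O\big(\|f\|e^{(h-\kappa)r}\big).
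\end{equation}

\begin{lemma}\label{lem:equi}
There are $\kappa_0\in(0,\frac12]$ and measures $d\mu=\beta_je^{hr/2}dr$ on $\Omega_j$, with $\beta_j>0$, such that the following holds. If $F$ is Lipschitz in length and directions, and is supported on lengths in $[r,r+2]$ with $r\ge1$, then
\begin{align*}
\sum_{x\in\Gamma}F(\hat x)&=\int_\Omega F\,d\mu+O\big(\|F\|e^{(h-\kappa_0)r}\big),\\
\sum_{\lambda\in\Lambda_j}F(\hat\lambda)&=\int_{\Omega_j}F\,d\mu+O\big(\|F\|e^{(h/2-\kappa_0)r}\big).
\end{align*}
\end{lemma}
\begin{proof}
Cut $[r,r+2]$ into intervals of length about $e^{-\kappa r/2}$. On each of them apply \eqref{eq:GN}, or the elementary count of lattice points in Euclidean balls. If $\Gamma$ does not preserve orientation, write $\Gamma=\Gamma^+\sqcup\Gamma^+b$. By \eqref{eq:replace} the lengths and directions of $\widehat{xb}$ and $\hat xb$ are exponentially close. As $\mu$ is invariant, the result for $\Gamma^+$ gives the one for $\Gamma^+b$.
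\end{proof}

The next estimate will rule out periodic segments.

\begin{lemma}\label{lem:central}
Uniformly in $u\in\Gamma\setminus\{1\}$, there are $O(e^{s/4+(h-1/2)r})$ elements $z\in\Gamma$ with $|z|\le r$ and $|z^{-1}uz|\le s$.
\end{lemma}
\begin{proof}
The function $q(\xi)=\langle\xi,u\xi\rangle$ is a non-zero polynomial of degree at most $2$ on $\BS$. Its maximum tends to infinity with $|u|$, so it is bounded below independently of $u$. On each great circle through a maximum, $q$ is a trigonometric polynomial of degree at most $2$. Hence $\{q\le\epsilon\}$ has measure $O(\epsilon^{1/4})$.

A point at distance $\rho$ from $o$ in direction $\xi$ is $p=\frac12(e^\rho\xi+e^{-\rho}\xi')$, with $\xi'$ antipodal to $\xi$. So $\langle p,up\rangle\ge\frac14e^{2\rho}q(\xi)$. The set of $p$ with $\rho\le r+1$ and $d(p,up)\le s+2$ thus has volume $O(\int_0^{r+1}e^{h\rho+(s-2\rho)/4}d\rho)$. It contains the unit ball around each of our points $zo$, and these balls have bounded overlap.
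\end{proof}

\section{Templates}\label{sec:templates}

We now introduce the words that parametrize our geodesics.

\subsection*{Words and presentations}
A \emph{word} is an expression $\tau=t_1c_1\cdots t_mc_m$, with $m\ge1$, \emph{coefficients} $c_i\in\Gamma$, and symbols $t_i$ coming from two kinds of letters. A \emph{band letter} $x$ occurs once as $x$ and once as $x^{-1}$. A \emph{cusp letter} occurs once and belongs to one of the cusps. All our words have at most $6g-3$ letters. We identify words which differ by renaming letters or by exchanging the roles of $x$ and $x^{-1}$. Indices are extended periodically to $\BZ$, and $i,i'$ are \emph{partners} if $t_i$ and $t_{i'}$ are inverse symbols.

An \emph{assignment} $\bx$ gives each band letter a value in $\Gamma$, and each letter of the $j$-th cusp a value in $\Lambda_j$. We use the same name for a letter and its value, and write $\tau(\bx)\in\Gamma$ for the resulting product. Set
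$$\|\tau\|=\sum_{i=1}^m|c_i|,\qquad\|\bx\|=\sum_{i=1}^m|t_i|.$$
Band letters count twice in $\|\bx\|$. So by \eqref{eq:crude} a word has $\CE(0)$ assignments with $\|\bx\|\le L$. There are $e^{O(R)}$ words with $\|\tau\|\le R$.

If $\ell(\tau(\bx))\ge1$, we call $(\tau,\bx)$ a \emph{presentation} of the closed geodesic $\tau(\bx)$. Its \emph{cost} is
$$\cost(\tau,\bx)=\|\bx\|+2\|\tau\|-\ell(\tau(\bx)).$$
The cost is at least $\|\tau\|$. A presentation of small cost follows the axis closely:

\begin{lemma}\label{lem:shadow}
Let $(\tau,\bx)$ have cost at most $T\ge1$. Let $\gamma=p_1\tau(\bx)p_1^{-1}$ with $p_1\in\Gamma$, let $A:\BR\to\BH^n$ be its oriented unit speed axis, and define $p_i$ for $i\in\BZ$ by $p_{i+1}=p_it_ic_i$. There is an increasing sequence of intervals $I_i\subset\BR$ with disjoint interiors such that:
\begin{enumerate}
\item $I_{i+m}=I_i+\ell(\gamma)$, and the gaps have length at most $T$;
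\item $|t_i|-T\le|I_i|\le|t_i|$, and partners have intervals of equal length;
\item $A$ maps the ends of $I_i$ within $O(T)$ of $p_io$ and $p_it_io$.
\end{enumerate}
A geodesic of length at most $L$ has $L^Ce^{O(T)}$ presentations of cost at most $T$.
\end{lemma}
\begin{proof}
The broken geodesic through the points $p_io$ and $p_it_io$ is $\gamma$-invariant, and a period has length at most $\ell(\gamma)+T$. Since $d(p,\gamma p)\ge\ell(\gamma)+2d(p,A)-C$, it stays within $O(T)$ of $A$. Its projection to $A$ is $1$-Lipschitz and loses at most $T$ in a period. So we get the intervals by rescaling its arc length parameter to have period $\ell(\gamma)$.

For the last claim, fix $\gamma$ and multiply $p_1$ by a power of $\gamma$. The points of one period then lie within $O(T)$ of $A([0,2L])$, and the corresponding group elements determine the presentation up to finitely many choices.
\end{proof}

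We need two operations on pairs $(\tau,\bx)$. Neither changes the conjugacy class of $\tau(\bx)$. To \emph{freeze} some of the letters, but not all, is to absorb their values cyclically into the coefficients. A \emph{move} is a cyclic rotation followed by a change of variables
$$t_i\mapsto a_it_ib_i,\qquad c_i\mapsto b_i^{-1}c_ia_{i+1}^{-1}\qquad(a_i,b_i\in\Gamma).$$
Here we require $a_{i'}=b_i^{-1}$ whenever $i,i'$ are partners. If $t_i$ belongs to the $j$-th cusp, we require $a_i,b_i\in\Gamma_j$ and $a_ib_i\in\Lambda_j$. The \emph{size} of the move is the maximum of the $|a_i|$ and $|b_i|$. Moves can be composed and inverted, and they are bijective on assignments.

A word is \emph{reduced} if it does not contain, cyclically, both $tct'$ and its inverse, where $t$ and $t'$ come from distinct band letters.

\subsection*{Diagrams}
Let $S$ be a compact oriented surface of genus $g$ with connected boundary. A \emph{diagram of genus $g$} is a cell decomposition of $S$ with labeled oriented edges, of the following kind. Some pairwise disjoint faces are \emph{bands}. A band is a rectangle with two opposite sides on $\partial S$, labeled by a band letter of its own. Its other two sides, the \emph{ends}, are essential proper arcs labeled $1$, and ends of different bands are not isotopic. All other labels are in $\Gamma$, and the product around every face is trivial. Reading along $\partial S$ gives a word in the band letters, or an element of $\Gamma$ if there are no bands.

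Suppose that there are $k\ge1$ bands. The $2k$ arcs of $\partial S$ between them are the \emph{corners}. Let $Y$ run over the components of the complement of the bands, and let $r_Y$ be the number of corners in $Y$. From $\sum\chi(Y)=1-2g+k$ we get
\begin{equation}\label{eq:euler}
6g-3=k+\sum_Y\big(r_Y-3\chi(Y)\big).
\end{equation}
Disks have $r_Y\ge3$, so no summand is negative. If $Y$ is not a disk, its summand is at least $2$.

\begin{definition}
A word is a \emph{$g$-template} if the following hold.
\begin{enumerate}
\item Whatever values its cusp letters are given, the result can be read along the boundary of a diagram of genus $g$.
\item It has at most $6g-3$ letters. If it has a cusp letter and $\Gamma$ has no cuspidal axis, it has at most $6g-6$ letters.
\end{enumerate}
\end{definition}

We also use this definition, and the next two results, for genera smaller than $g$.

\begin{lemma}\label{lem:template}
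Freezing and moves take $g$-templates to $g$-templates. Every value of a $g$-template has commutator length at most $g$, and less than $g$ if the template is not reduced.
\end{lemma}
\begin{proof}
A frozen band becomes an ordinary face. A change of variables cuts each band into three rectangles and permutes the values of the cusp letters. This proves the first claim. Once all letters have values, a diagram defines a homomorphism $\pi_1(S)\to\Gamma$, which gives the bound $g$.

If the word contains $tct'$ and its inverse, then the two corners involved and two ends form a simple closed curve with trivial label. It does not bound a disk, because the two ends are not isotopic. Surgery along it lowers the genus of the component containing $\partial S$.
\end{proof}

\subsection*{Existence of efficient presentations}

\begin{proposition}\label{prop:exist}
For $1\le R\le L$, all but $\CE(\kappa R)$ geodesics in $\BFB_g(L)$ have a presentation of cost at most $R$ by a $g$-template.
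\end{proposition}
\begin{proof}
We may assume that $\gamma\in\BFB_g(L)$ is long. Choose $\rho:\pi_1(S)\to\Gamma$ sending the boundary to $\gamma$.

\emph{Step 1: short arcs.} Triangulate $S$ with a single vertex, lying on $\partial S$. We define a $\rho$-equivariant Lipschitz map $f:\tilde S\to\BH^n$. Send edges to geodesic segments, in such a way that boundary lines go to translates of the axis of $\gamma$. Give the edges the pulled back length measure.

In each triangle, cut each side in two so that the two pieces at each vertex have equal length. The cut points divide the triangle into a central triangle and three outer ones, possibly degenerate. Foliate each outer triangle by segments joining points equidistant from its vertex. Map these segments to geodesic segments, and extend $f$ to the central triangle by coning. Then $f$ has bounded area on $S$. By thinness of hyperbolic triangles, a segment at distance $s$ from the cut points has image of length $O(e^{-s})$. So the integral of these lengths for the transverse measure is bounded.

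The segments fit together to leaves. Passing from one edge crossing to the next is injective and preserves a finite measure, and a crossing which enters from $\partial S$ has no predecessor. Hence almost every leaf starting on $\partial S$ is a compact arc, and the integral over $\partial S$ of the lengths of the images of these arcs is bounded.

Call such an arc \emph{short} if its image has length at most $1$ and it starts at distance more than $1$ from the vertex. Outside of a set of measure less than $C_0/2$, where $C_0$ depends only on $g$, every point of $\partial S$ starts a short arc. Short arcs are essential. Indeed, a lift does not backtrack in the tree dual to the triangulation of $\tilde S$, so it joins different boundary edges. If these were on the same boundary line, the images of its endpoints would be more than $1$ apart.

\emph{Step 2: bands.} We take the horoballs to be more than $C_0+4$ apart. Call a point of $\partial S$ \emph{thick} if its image is at distance more than $2$ from all horoballs. Choose finitely many short arcs starting at thick points, so that every open thick interval of length $C_0$ contains a starting point. Such intervals exist because $\gamma$ is long and loxodromic. The chosen arcs in one isotopy class span a rectangle, which we thicken slightly if there is only one arc. These rectangles are disjoint, and they are our bands. The images of their ends have diameter at most $2$ and miss the horoballs.

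For each vertex $v$ of a lifted band choose $k_v\in\Gamma$ with $d(k_vo,f(v))=O(1)$. Do this equivariantly, with the same choice at both vertices of an end. Complete the bands to any cell decomposition, extend $v\mapsto k_v$ equivariantly in any way, and label the edge $vv'$ by $k_v^{-1}k_{v'}$. Replacing the labels on the sides of the bands by letters, we get a diagram and a presentation $(\tau_0,\bx_0)$ of $\gamma$ with
$$\|\bx_0\|+\|\tau_0\|\le\ell(\gamma)+C.$$

A corner contains no thick interval of length $C_0$. So either it has bounded length, or the image of a lift meets exactly one horoball $B$, in an interval, and has both endpoints near $\partial B$. We call a corner \emph{cuspidal} if its image meets a horoball. Its coefficient can then be written as $c_i=a_i\lambda_ib_i$ with $a_i,b_i$ bounded, $\lambda_i\in\Lambda_j$ and $B=k_va_iB_j$, where $v$ is the initial vertex of the lifted corner. By \eqref{eq:crude} there are $\CE(0)$ possibilities for all these data. This proves the proposition for bounded $R$, so assume that $R$ is large.

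\emph{Step 3: constrained corners.} Given a cuspidal corner, let $\tilde F$ be the component of $f^{-1}(B)$ which meets its lift, and let $H\subset\pi_1(S)$ be the stabilizer of $\tilde F$. Then $F=H\backslash\tilde F$ is an open subset of $S$. It misses the ends, and hence the bands. The group $\rho(H)$ preserves $B$; let $Q$ be its finite group of linear parts. Call the corner \emph{free} if $Q$ fixes no non-zero vector, and \emph{constrained} otherwise.

Suppose that the corner $i_0$ is constrained. Take a fixed vector $w\ne0$ of $Q$ from a finite list chosen in advance. In upper half-space coordinates with $B=\{(z,y):y>1\}$, consider the form $\alpha=b(y)\,w\cdot dz$, where $b$ is smooth, $b=0$ for $y\le2$, and $b=1$ for $y\ge3$. It is $\rho(H)$-invariant and $d\alpha$ is bounded. The restriction of $f^*\alpha$ to $\tilde F$ descends to $F$ and extends by zero to $S$. By Stokes' theorem and the area bound, its integral over $\partial S$ is $O(1)$. (This is the argument behind the quasimorphisms of Barge and Ghys \cite{BG}.)

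Only cuspidal corners contribute to this integral, and a geodesic has bounded horizontal displacement in $\{1\le y\le3\}$. Therefore
$$\sum_iw_i\cdot\lambda_i=O(1),$$
where the vectors $w_i$ come from a fixed finite set and $w_{i_0}\ne0$. Given the other data, this confines $\lambda_{i_0}$ to a bounded neighborhood of a hyperplane. So only $\CE(\epsilon R/2)$ geodesics have a constrained corner with $|\lambda_{i_0}|>\epsilon R$. We discard them.

For the others, we turn $\lambda_i$ into a cusp letter at each free corner. This gives a presentation $(\tau,\bx)$ of cost at most $C\epsilon R+C$, which is at most $R$ for small $\epsilon$. It remains to see that $\tau$ is a $g$-template.

\emph{Step 4: free corners.} If the component $Y$ contains a free corner, then $H$ is non-trivial, so $Y$ is not a disk. If $Y$ is an annulus, then $H$ is cyclic. The linear part of the image of a generator then fixes no non-zero vector, so the fixed point set of this element is a cuspidal axis. Condition (2) now follows from \eqref{eq:euler}.

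For (1), treat each set $F$ containing free corners separately. Choose a compact connected subsurface $F'\subset F$ which has the same group $Q$ and meets each of these corners in an arc. Choose the cell decomposition so that $F'$ is a subcomplex, and choose the $k_v$ over $F'$ so that $f(v)\in k_vB_j$. All labels in $F'$ then lie in $\Gamma_j$.

We can give a cusp letter any other value by multiplying the label of an edge of $F'\cap\partial S$ by an element of $\Lambda_j$. After doing so at all these corners, the products around the faces of $F'$ lie in $\Lambda_j=N_j\Lambda^0_j$. They form $N_j$ times a $2$-cochain with coefficients in the local system $\Lambda_j^0$. By multiplying the labels of interior edges of $F'$ by elements of $\Lambda_j^0$, we can change these products by any coboundary relative to $\partial F'$. By Poincar\'e duality, $H^2(F',\partial F';\Lambda_j^0)$ is the group of $Q$-coinvariants of $\Lambda_j^0$. Since $\sum_{q\in Q}q=0$, this group is killed by $|Q|$, which divides $N_j$. So we can make all products trivial again, without changing any label on $\partial F'$ or outside of $F'$. This is the required diagram.
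\end{proof}

\section{Generic presentations}\label{sec:generic}

In this section we show that, for most geodesics, any two efficient presentations are related by freezing and a move. The hypothesis is a small cancellation condition.

\begin{definition}
An assignment is \emph{$T$-generic} if the following hold for all band symbols $s$ and $t$.
\begin{enumerate}
\item[(G1)] The segment $[o,to]$ stays within $T$ of $\Gamma o$.
\item[(G2)] Suppose that $u\in\Gamma$ and that the oriented segments $[o,so]$ and $u[o,to]$ have subsegments of length $T$ which, parametrized by arc length, stay within $1$ of each other. Then $s$ and $t$ are the same symbol and $u=1$.
\end{enumerate}
\end{definition}

This property survives freezing and increasing $T$.

\begin{lemma}\label{lem:generic}
For any word, only $\CE(\kappa T)$ assignments with $\|\bx\|\le L$ fail to be $T$-generic.
\end{lemma}
\begin{proof}
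We may assume that $T$ is large. Fix a small $\epsilon>0$ and let $D=\epsilon^2T$. In each case below we factor the offending letters and count the factors with \eqref{eq:crude}.

If $[o,xo]$ leaves the $D$-neighborhood of $\Gamma o$, then it goes deep into a horoball. So $x=a\lambda b$ with $\lambda$ in some $\Lambda_j$, $|\lambda|\ge2D-C$ and $|a|+|\lambda|+|b|\le|x|+C$. This accounts for $\CE(hD)$ assignments. In the remaining ones we can cut the segments anywhere, adding $O(D)$ to the total length.

Suppose that (G2) fails. Then there are band letters $x,x'$, with segments $p,p'$ parametrized by arc length, an isometry $\iota:I\to I'$ between intervals of length $T$, and $u\in\Gamma$, such that $d(up(s),p'(\iota s))\le1$ on $I$. Moreover $u\ne1$ if the two letters agree and $\iota$ is a translation.

Assume first that the letters differ, or $\iota$ is a reflection, or $\iota$ translates by at least $\epsilon T$. Then some subsegment of length $\epsilon T$ does not overlap its counterpart. Approximate its ends by $ao$ and $azo$, and those of the counterpart by $uao$ and $uazo$. This factors the letters so that $z^{\pm1}$ occurs twice, with $|z|\ge\epsilon T-2D$. As $z$ is chosen only once, there are $\CE(h\epsilon T-O(D))$ such assignments.

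Otherwise $u\ne1$ and $\iota$ translates by less than $\epsilon T$. Write $x=azb$, with $ao$ and $azo$ near the ends of $p(I)$. Then $|z|=T+O(D)$, and both $u_1=a^{-1}ua$ and $z^{-1}u_1z$ have length $O(\epsilon T)$. Applying Lemma \ref{lem:central} to each possible $u_1$, we get $\CE(T/2-O(\epsilon T))$ assignments.
\end{proof}

\begin{proposition}\label{prop:rigid}
There are constants $K_2>K_1>1$ such that the following holds for all $T\ge1$. Let $(\sigma,\bx)$ and $(\tau,\by)$ be $T$-generic presentations of the same geodesic, both of cost at most $T$. Assume that all letters of $\bx$ are longer than $K_2T$. Let $(\tau',\by')$ be obtained by freezing the letters of $\by$ of length at most $K_1T$. If $\sigma$ and $\tau'$ are reduced, then a move of size at most $K_2T$ takes $(\sigma,\bx)$ to $(\tau',\by')$.
\end{proposition}
\begin{proof}
We choose $K_1$ large and $K_2$ much larger; implied constants depend on neither. Write $\sigma=t_1c_1\cdots t_mc_m$ and $\tau'=s_1d_1\cdots s_{m'}d_{m'}$. Apply Lemma \ref{lem:shadow} to $(\sigma,\bx)$ and $(\tau,\by)$ with the same element $\gamma$. We get elements $p_i$ and intervals $I_i$ for the symbols $t_i$, and elements $q_j$ and intervals $J_j$ for the unfrozen symbols $s_j$. The gaps between the $I_i$ are $O(T)$, and those between the $J_j$ are $O(K_1T)$. We speak of band intervals and cusp intervals. Our goal is to match the two families.

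\emph{Cusp intervals.} If $t_i$ is a letter of the $k$-th cusp, then the ends of $p_i[o,t_io]$ are near the boundary of the horoball $p_iB_k$. So $I_i$ agrees up to $O(T)$ with the interval that $A$ spends in this horoball, and its midpoint has depth $|I_i|/2-O(T)$. The same holds for the $J_j$. By (G1), the axis stays within $O(T)$ of $\Gamma o$ outside of the cusp intervals $I_i$, and within $O(K_1T)$ outside of the cusp intervals $J_j$. Hence the midpoint of a cusp interval of either family lies in a cusp interval of the other, with the same horoball. The cusp intervals of the two families thus agree up to $O(T)$.

\emph{Band intervals.} Let $j,j'$ be partners, let $v=q_{j'}(q_js_j)^{-1}$, and let $\iota$ be the reflection of $\BR$ taking $J_j$ to $J_{j'}$. Then $d(vA(s),A(\iota s))=O(T)$ for $s\in J_j$. Say that $J_j$ \emph{overlaps} $I_i$ if $|J_j\cap I_i|\ge C_1T$, where $C_1$ is a large constant chosen before $K_1$. Only boundedly many $I_i$ meet $J_j$, so $J_j$ overlaps at least one.

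Suppose that $J_j$ overlaps $I_i$. Then a definite fraction of $\iota(J_j\cap I_i)$ lies in a single $I_{i'}$. By the previous step, $I_i$ and $I_{i'}$ are band intervals. The segments $vp_i[o,t_io]$ and $p_{i'}t_{i'}[o,t_{i'}^{-1}o]$ stay within $O(T)$ of each other along a length which is a large multiple of $T$. By hyperbolicity they stay within $1$ along a length $T$. So (G2) shows that
\begin{equation}\label{eq:match}
i,i'\text{ are partners and }v=p_{i'}(p_it_i)^{-1}.
\end{equation}
In particular $v$ maps one whole segment to the other, and $\iota I_i=I_{i'}$ up to $O(T)$.

We claim that $J_j$ overlaps only one interval. Otherwise it overlaps some $I_i$ and $I_{i+1}$, and \eqref{eq:match} holds for $(i,i')$ and for $(i+1,i'-1)$. Then
\begin{equation}\label{eq:bigon}
c_i=(vp_it_i)^{-1}vp_{i+1}=p_{i'}^{-1}p_{i'-1}t_{i'-1}=c_{i'-1}^{-1},
\end{equation}
so $\sigma$ contains $t_ic_it_{i+1}$ and its inverse. As $\sigma$ is reduced, $t_i$ and $t_{i+1}$ come from the same letter, which means that $i'-1\equiv i$ modulo $m$. Now the interior of $J_j$ contains the gap after $I_i$, and that of $J_{j'}$ contains the gap after $I_{i'-1}$. These gaps differ by a multiple of $\ell(\gamma)$. This is impossible, because $j\not\equiv j'$ modulo $m'$. The claim follows.

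Let $I_{\pi(j)}$ be the interval that $J_j$ overlaps. It contains $J_j$ up to $O(T)$, and \eqref{eq:match} holds with $i=\pi(j)$ and $i'=\pi(j')$. Every band interval $I_i$ arises in this way, since it is much longer than the gaps between the $J_j$.

Next we show that $\pi$ is injective. Fix partners $i,i'$. Each $j\in\pi^{-1}(i)$ has a unique partner $j'\in\pi^{-1}(i')$. By \eqref{eq:match} all these pairs have the same element $v$, and the same reflection up to $O(T)$. So $j\mapsto j'$ is an order reversing bijection between two blocks of consecutive integers. If the first block contained $j$ and $j+1$, the computation \eqref{eq:bigon} would show that $\tau'$ contains $s_jd_js_{j+1}$ and its inverse. Here $j$ and $j+1$ are not partners, because $\pi$ takes partners to partners. This contradicts that $\tau'$ is reduced.

\emph{The move.} We have matched the two families, respecting order and period. After a rotation we have $m=m'$, and $I_i=J_i$ up to $O(K_1T)$. Put
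$$a_i=q_i^{-1}p_i,\qquad b_i=(p_it_i)^{-1}q_is_i .$$
These elements are periodic in $i$ and have length $O(K_1T)$. They satisfy $s_i=a_it_ib_i$ and $d_i=b_i^{-1}c_ia_{i+1}^{-1}$. For partners, \eqref{eq:match} gives $a_{i'}=b_i^{-1}$. If $t_i$ belongs to the $k$-th cusp, then so does $s_i$, and $p_iB_k=q_iB_k$. Hence $a_i,b_i\in\Gamma_k$ and $a_ib_i=(a_it_i^{-1}a_i^{-1})s_i\in\Lambda_k$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

In this section we prove Theorem \ref{thm:main} with $\deg P\le6g-4$. Equality follows from Theorem \ref{thm:coeff}. The main step is the following.

\begin{proposition}\label{prop:PR}
There is $C_*$ such that for every large $R$ there is a polynomial $P_R$ of degree at most $6g-4$ with
\begin{equation}\label{eq:PR}
|\BFB_g(L)|=P_R(L)\,e^{hL/2}+\CE(\kappa R)\qquad\text{for all }L\ge C_*R.
\end{equation}
The implied constants do not depend on $R$.
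\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:PR} we have $P_{R+1}-P_R=O(R^Ce^{-\kappa R})$ on the interval $[2C_*R,3C_*R]$. The degrees are bounded, so the coefficients of this difference satisfy a bound of the same form. Hence $P_R$ converges along the integers to a polynomial $P$, and $P(L)-P_R(L)=O(L^Ce^{-\kappa R})$ for $L\ge R$. Now take $R=\lfloor L/C_*\rfloor$.
\end{proof}

The rest of the section proves Proposition \ref{prop:PR}.

\subsection*{Weights}
Let $\psi$ be $1$ on $(-\infty,R-1]$, $0$ on $[R,\infty)$, and linear in between. A \emph{candidate} is a presentation by a $g$-template, with cost at most $R$, of a geodesic of length at most $L$. Let $Z(\gamma)$ be the sum of $\psi(\cost)$ over the candidates presenting $\gamma$. Give such a candidate the \emph{weight}
$$\frac{\psi(\cost)}{\max\{1,Z(\gamma)\}}\ \text{ if }\cl(\gamma)=g,\qquad 0\ \text{ if }\cl(\gamma)<g.$$
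For $\gamma\in\BFB_g(L)$ the weights add up to $\min\{1,Z(\gamma)\}$. By Proposition \ref{prop:exist}, the sum of all weights is $|\BFB_g(L)|+\CE(\kappa R)$.

Let $T_0=K_0R$, where $K_0>K'>1$ are constants. Call a geodesic $\gamma$ with $\cl(\gamma)\le g$ \emph{good} if it has a presentation of cost at most $K'R$ by a $\cl(\gamma)$-template, and all its presentations of cost at most $K'R$ are $T_0$-generic. By Proposition \ref{prop:exist} and Lemma \ref{lem:generic}, the number of geodesics of length at most $L$ which are not good is
$$\CE(\kappa K'R)+\CE(\kappa K_0R-CK'R).$$
Each of them has $L^Ce^{O(R)}$ candidates, by Lemma \ref{lem:shadow}. We fix $K'$, and then $K_0$, so large that all but $\CE(R)$ candidates present good geodesics.

\subsection*{Separating the scales}
Set $T_i=K^iT_0$, where $K$ is a large constant. The constants in expressions $O(R)$, $O(T_i)$ and $O(T)$ below do not depend on $K$. We choose $C_*$ after $K$.

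The \emph{level} of a candidate $(\tau,\by)$ is the least $i\ge0$ such that no letter has length in $(T_i,T_{i+1}]$. It is at most $6g-3$. The candidates whose letters all have length at most $T_i$ number $\CE(R)$ if $C_*$ is large, and we ignore them. For the others, freeze the letters of length at most $T_i$. This gives a presentation $(\sigma,\bx)$ of cost at most
$$T=13g\,T_i,$$
all of whose letters are longer than $T_{i+1}$.

The \emph{type} $\st$ of the candidate consists of $\tau$, the level $i$, and the frozen letters with their values. It determines $\sigma$. There are $e^{O(T_i)}$ types of level $i$. The candidates of type $\st$ correspond exactly to the assignments $\bx$ of $\sigma$ for which all letters are longer than $T_{i+1}$, $\ell(\sigma(\bx))\le L$, and the unfrozen pair $\phi_\st(\bx)=(\tau,\by)$ has cost at most $R$.

More generally, a \emph{refinement} of $\sigma$ is a map $\phi:\bx\mapsto(\tau,\by)$ of the following form. The word $\tau$ is a fixed $g$-template with $\|\tau\|\le R$. Some of its letters receive constant values, and freezing these gives the image of $(\sigma,\bx)$ under a fixed move. Let $\mathcal R_\st$ be the set of those maps for which the constants have length at most $K_2T$ and the move has size at most $K_2T$. It has $e^{O(T)}$ elements. Define
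$$Z_\st(\bx)=\sum_{\phi\in\mathcal R_\st}\psi(\cost\phi(\bx)),\qquad W_\st(\bx)=\frac{\psi(\cost\phi_\st(\bx))}{\max\{1,Z_\st(\bx)\}}.$$
Finally, call $\sigma$ and $\st$ \emph{exact} if $\sigma$ is reduced and is not a $g'$-template for any $g'<g$.

\begin{lemma}\label{lem:local}
With $\CE(R)$ exceptions, a candidate of type $\st$ has weight $W_\st(\bx)$ if $\st$ is exact, and weight $0$ otherwise.
\end{lemma}
\begin{proof}
If $\st$ is not exact, then $\cl(\gamma)<g$ by Lemma \ref{lem:template}. So let $\st$ be exact and $\gamma$ good. Consider any presentation of $\gamma$ of cost at most $K'R$ by a $\cl(\gamma)$-template. By Lemma \ref{lem:template} it is reduced after any freezing. So Proposition \ref{prop:rigid} applies to it and to $(\sigma,\bx)$. As such a presentation exists, $\sigma$ is a $\cl(\gamma)$-template, and thus $\cl(\gamma)=g$. It then follows that every candidate presenting $\gamma$ is $\phi(\bx)$ for some $\phi\in\mathcal R_\st$. Conversely, every $\phi(\bx)$ presents $\gamma$.

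Hence $Z(\gamma)=Z_\st(\bx)$, unless two distinct maps in $\mathcal R_\st$ agree at $\bx$. Two such maps have the same constant letters, since the other letters are much longer. So $\bx$ satisfies an equation $t'=atb$ which is not an identity, where $t,t'$ are symbols of the same kind and $|a|,|b|=O(T)$. For band symbols this contradicts (G2) if $K$ is large. For cusp letters it confines one letter, given the others, to an affine hyperplane. Summing over all equations and all types of level $i$, this happens for $\CE(T_{i+1}/2-O(T_i))$ candidates.
\end{proof}

\subsection*{From sums to integrals}
An \emph{ideal assignment} of $\sigma=t_1c_1\cdots t_mc_m$ gives band letters values in $\Omega$, and letters of the $j$-th cusp values in $\Omega_j$. The product measure on ideal assignments is again called $\mu$. For an ideal assignment we define
\begin{equation}\label{eq:ideal}
\ell(\bx)=\log\tr\sigma(\bx)=\|\bx\|+\log\Delta,\qquad\Delta=\prod_{k=1}^m[t_k^-,c_kt_{k+1}^+]\le e^{\|\sigma\|}.
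\end{equation}
Moves, refinements, costs and $W_\st$ now make sense for ideal assignments; the cost is infinite if $\Delta=0$. By \eqref{eq:axb} and \eqref{eq:ideal}, each $\cost\phi(\bx)$ depends only on the directions of the letters. So $W_\st$ depends only on the directions. It vanishes unless $|\log\Delta|=O(T)$, and it has Lipschitz constant $e^{O(T)}$.

Let $\bx$ be an ordinary assignment with all letters longer than $T_{i+1}$. By \eqref{eq:replace} we have
$$W_\st(\bx)-W_\st(\hat\bx)=O\big(e^{O(T)-T_{i+1}/2}\big).$$
The same bound holds for $\ell(\sigma(\bx))-\ell(\hat\bx)$ whenever one of the two weights is non-zero.

Set $\eta=e^{-\kappa_0T_{i+1}/2}$. Approximate the conditions $\ell\le L$ and $|t_k|>T_{i+1}$ from above and below by piecewise linear cutoffs of width $\eta$. Use a partition of unity in the lengths, and apply Lemma \ref{lem:equi} to one letter at a time. Both the smoothing error and the error in the lemma are $\eta\,e^{O(T)}\CE(0)$. Thus the sum of $W_\st$ over the candidates of type $\st$ is
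\begin{equation}\label{eq:integral}
\int_{\{\ell\le L,\ \text{all }|t_k|>T_{i+1}\}}W_\st\,d\mu+\CE\big(\kappa_0T_{i+1}/2-O(T_i)\big).
\end{equation}
For large $K$, the errors add up over all types to $\CE(R)$.

To evaluate the integral, fix the directions and use $s=\|\bx\|$ as a variable. If $\sigma$ has $k$ letters, the integral over their lengths is a positive constant times
$$\int_{s_0}^{L-\log\Delta}(s-s_0)^{k-1}e^{hs/2}\,ds,\qquad s_0=mT_{i+1}.$$
For large $C_*$ the upper limit exceeds $s_0$. The result is then $e^{hL/2}$ times a polynomial in $L$ of degree $k-1$, plus $O(e^{hs_0/2})$. Now integrate over the directions and sum over the exact types, whose set does not depend on $L$. The terms $O(e^{hs_0/2})$ add up to $\CE(R)$ if $C_*$ is large. Since $k\le6g-3$, Lemma \ref{lem:local} yields Proposition \ref{prop:PR}.\qed

\section{The first two coefficients}\label{sec:coeff}

In this section we prove Theorem \ref{thm:coeff}. Set $E=6g-3$. We have just seen that only words $\sigma$ with $E$ or $E-1$ letters affect the first two coefficients.

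\subsection*{Fat graphs}
We consider fat graphs whose thickening has genus $g$ and connected boundary. Let $\CX_3$ be the set of isomorphism classes of trivalent ones. Let $\CX_4$ be the set of those with one vertex of degree $4$ and all others trivalent. Write $m_d=\sum_{X\in\CX_d}1/|\Aut X|$. Then
\begin{equation}\label{eq:mass}
m_3=\frac2{12^g}\cdot\frac{(6g-5)!}{g!\,(3g-3)!},\qquad 2m_4=E\,m_3.
\end{equation}
The first formula is due to Bacher and Vdovina \cite{BV}. The second holds because a graph in $\CX_3$ has no loops, so each edge can be collapsed, while a vertex of degree $4$ can be split in two ways.

For $X\in\CX_3\cup\CX_4$, let $w_X$ be the word with trivial coefficients read along the boundary. It is a reduced $g$-template with more than $6g-9$ letters, so it is exact. Conversely, let $\sigma$ be a $g$-template with at least $E-1$ band letters and no cusp letters. By \eqref{eq:euler} the complement of the bands consists of disks, and the dual graph $X$ is in $\CX_3\cup\CX_4$. The coefficients around each disk multiply to $1$, so a move of size at most $\|\sigma\|$ takes $\sigma$ to $w_X$. We say that $\sigma$ has \emph{shape} $X$. The moves from $w_X$ to itself form the group $\mathcal G_X=\Gamma^{\mathrm{vert}(X)}\rtimes\Aut X$.

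\subsection*{Volumes}
On the space of directions of a word consider the measure $\nu$ with density $\Delta^{-h/2}$. By \eqref{eq:ideal}, $\mu$ is a constant times $e^{h\ell/2}$ times the product of $\nu$ and Lebesgue measure on the lengths. The constant is $\beta^k$ if there are $k$ band letters and no cusp letters. Moves preserve $\mu$ and $\ell$, and they translate the lengths by functions of the directions. So they preserve $\nu$.

For $w_X$ there is one direction for each half-edge, and $\nu$ is the product over the vertices of the measures
$$d\nu_d=\prod_{k\in\BZ/d}[\xi_k,\xi_{k+1}]^{-h/2}\,d\xi_k\qquad\text{on }\BS^d.$$
The \emph{center} of $(\xi_1,\xi_2,\xi_3)$ is the projection of $\xi_3$ to the geodesic $\xi_1\xi_2$. On $\BS^4$ we use the invariant function
$$l=\frac12\log\frac{[\xi_2,\xi_3][\xi_4,\xi_1]}{[\xi_1,\xi_2][\xi_3,\xi_4]}.$$

\begin{lemma}\label{lem:volume}
The center map takes $\nu_3$ to a multiple of the hyperbolic volume, and
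$$V:=\nu_3(\Gamma\backslash\BS^3)=4^h\,\omega_{h-1}\,\omega_h^{-2}\vol(M).$$
The map $(\xi_1,\dots,\xi_4)\mapsto((\xi_1,\xi_2,\xi_3),l)$ takes $\nu_4$ to $\beta V\,\nu_3\otimes dl$.
\end{lemma}
\begin{proof}
In stereographic coordinates $z_k\in\BR^h$ we have
$$d\nu_d=(2^h/\omega_h)^d\prod_k|z_k-z_{k+1}|^{-h}dz_k.$$
A M\"obius map sending $a,b$ to $0,\infty$ takes the measure $|a-b|^h|z-a|^{-h}|z-b|^{-h}dz$ to $|z|^{-h}dz$. So the function $s=\log(|z-a|/|z-b|)$ takes it to $\omega_{h-1}ds$. This function is the arc length position of the projection of $z$ to the geodesic $ab$. The Liouville measure is $2^h|z_1-z_2|^{-2h}dz_1\,dz_2\,ds$. Integrating over $z_3$, we see that the center map takes $\nu_3$ to $(2^h/\omega_h)^3\,2^{-h}\omega_{h-1}\omega_h$ times the volume. Integrating over $z_4$, with $(a,b)=(z_1,z_3)$, gives the factor $2^h\omega_{h-1}/\omega_h=\beta V$.
\end{proof}

\subsection*{An invariant cutoff}
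Lengths of letters are not invariant under moves, so we replace them by quantities which are. Suppose that $\tau$ has shape in $\CX_3$. For a letter $y_e$, write $\tau=y_eUy_e^{-1}U'$ cyclically and set
$$l_e=\frac12\log\frac{\tr\tau(\by)}{\tr U(\by)\,\tr U'(\by)}.$$
This is invariant under moves. Moving $\tau$ to $w_X$ and expanding the traces as in \eqref{eq:ideal}, we find the following.
\begin{itemize}
\item If all letters are ideal, then $l_e-|y_e|$ is the sum, over the two ends of $e$, of $\frac12\log([\xi_1,\xi_2][\xi_1,\xi_3]/[\xi_2,\xi_3])$. Here $\xi_1$ is the direction of $e$, and $\xi_2,\xi_3$ are the other two directions at the vertex. In particular $\ell=2\sum_el_e$.
\item If all letters except $y_e$ are ideal, then $l_e=\pm l$, where $l$ is computed at the vertex of degree $4$ obtained by freezing $y_e$.
\end{itemize}
If the cost is at most $R$, each factor in \eqref{eq:ideal} is at least $e^{-O(R)}$ times its trivial upper bound. So $l_e=|y_e|+O(R)$ in both cases. By \eqref{eq:replace} this also holds whenever all non-ideal letters are longer than $T_1$.

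Let $\theta$ be $0$ on $(-\infty,2T_1]$, $1$ on $[2T_1+1,\infty)$, and linear in between. Put $\vartheta=\int_0^\infty(1-\theta)=2T_1+\frac12$. For a candidate $(\tau,\by)$, set $\Theta=\prod_e\theta(l_e)$ if $\tau$ has $E$ band letters, all longer than $T_1$. Otherwise set $\Theta=0$.

We now repeat the argument of Section \ref{sec:main}, splitting each weight into the portions $\Theta$ and $1-\Theta$. For the first portion we use level $0$, and nothing is frozen. For the second we redefine the level as the least $i\ge2$ such that no letter has length in $(T_i,T_{i+1}]$. Lemma \ref{lem:local} is unaffected. The derivation of \eqref{eq:integral} also applies with the extra factor: by \eqref{eq:replace} and the lower bound on the factors of the traces, $\Theta$ satisfies the same approximation and Lipschitz estimates as $W_\st$. In the second portion the unfrozen letters have $\theta(l_e)=1$, so there $\Theta$ depends only on directions. We need two sums.

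\begin{lemma}\label{lem:unfold}
If $X\in\CX_3$, then the sum over the types of level $0$ and shape $X$ satisfies
$$\sum_\st\int W_\st\,d\nu=\frac{V^{4g-2}}{|\Aut X|}+O(e^{-\kappa R}).$$
If $X\in\CX_4$, then the sum over the types of shape $X$ in the second portion satisfies
$$\sum_\st\int W_\st\cdot(1-\theta(|l|))\,d\nu=\frac{2\vartheta\beta V^{4g-2}}{|\Aut X|}+O(e^{-\kappa R}).$$
\end{lemma}
\begin{proof}
Move each integral to the directions of $w_X$, and fold it over the quotient by $\mathcal G_X$, which acts freely almost everywhere. The sum over types and over $\mathcal G_X$ becomes a sum over refinements of $w_X$. Let $Z_\infty$ be the sum of $\psi(\cost)$ over all refinements of $w_X$, with no bound on their size. Where all denominators $Z_\st$ that occur are equal to $Z_\infty$, the weights add up to $\min\{1,Z_\infty\}$. If this were $1$ everywhere, Lemma \ref{lem:volume} would give the main terms. It remains to estimate the exceptional sets.

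Let $X\in\CX_3$. An ideal assignment of $w_X$ has cost $O(R)$ only if all its centers are within $O(R)$ of $o$. So any two refinements of cost at most $R$ differ by a move of size $O(R)$. Taking $K_0$ large enough, we get $Z_\st=Z_\infty$. Conversely, if all centers are within $\epsilon R$ of $\Gamma o$, then an element of $\mathcal G_X$ makes the cost at most $R-1$, and $Z_\infty\ge1$. The remaining set has measure $O(e^{-\kappa R})$, because the volume of a cusp decays exponentially with depth.

Let $X\in\CX_4$. Only the region $|l|\le2T_1+1$ matters. There, a refinement of cost at most $R$ has at most one constant letter, of length at most $3T_1$. So its type has level $2$ and occurs in our sum, and $e^{O(T_1)}$ types contribute. A move of size $O(T_1)$ takes each frozen refinement to an ideal assignment of $w_X$ of cost $O(T_1)$. Consider the $\mathcal G_X$-invariant set where, at the vertex of degree $4$,
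$$\frac{[\xi_1,\xi_3]^2\,[\xi_2,\xi_4]^2}{[\xi_1,\xi_2][\xi_2,\xi_3][\xi_3,\xi_4][\xi_4,\xi_1]}\le e^{-\sqrt K\,T_1}.$$
On this set two directions are very close, so its contribution before folding is $e^{O(T_1)-\kappa\sqrt KT_1}$. This is negligible for large $K$. Off this set, cost $O(T_1)$ forces the centers of all triples at each vertex to be within $O(\sqrt KT_1)$ of $o$. This is much less than $T_2=KT_1$, so again $Z_\st=Z_\infty$.

Suppose finally that all these centers are within $\epsilon R$ of $\Gamma o$. By Lemma \ref{lem:volume} and cyclic symmetry, this fails on a set of measure $O(T_1e^{-\kappa R})$. Up to bounded error, $\xi_1,\dots,\xi_4$ span a tree whose two branch points are centers. If the tree separates $\{\xi_1,\xi_3\}$ from $\{\xi_2,\xi_4\}$, place the vertex at an orbit point near a branch point. Otherwise split the vertex as the tree does, and place the two new vertices at orbit points near the branch points. In both cases we get a refinement of cost $O(\epsilon R)$, so $Z_\infty\ge1$.
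\end{proof}

\subsection*{Proof of Theorem \ref{thm:coeff}}
Suppose first that there is no cuspidal axis. Then templates with at least $E-1$ letters have no cusp letters. We write each contribution as an integral of a density against $e^{hu}du$, where $u=\ell/2$ runs up to $L/2$.

In the first portion use the $l_e$ as coordinates in place of the lengths. The conditions $|y_e|>T_1$ are automatic where the integrand is non-zero. By Lemma \ref{lem:unfold} the density is $m_3\beta^EV^{4g-2}+O(e^{-\kappa R})$ times the $E$-fold convolution $\theta^{*E}(u)$. For $u\ge E(2T_1+1)$ this convolution is a polynomial, and
$$\theta^{*E}(u)=\frac{u^{E-1}}{(E-1)!}-E\vartheta\,\frac{u^{E-2}}{(E-2)!}+\cdots.$$

In the second portion, types with $E$ unfrozen letters have $\Theta=1$ and contribute nothing. Types with $E-1$ unfrozen letters have $\Theta=\theta(|l|)$ on the support of $W_\st$. Indeed, both sides vanish unless there is a frozen letter longer than $T_1$, and in that case $l_e=|l|$. So by Lemma \ref{lem:unfold} the density is
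$$\big(2m_4\vartheta\,\beta^EV^{4g-2}+O(e^{-\kappa R})\big)\frac{u^{E-2}}{(E-2)!}+\cdots.$$

The two portions together give new polynomials satisfying \eqref{eq:PR}, and these must converge to $P$ as $R\to\infty$. Since $2m_4=Em_3$, the terms in $u^{E-2}$ cancel in the limit. Hence the first two coefficients of $P$ are those of
$$e^{-hL/2}\,m_3\,(\beta^3V^2)^{2g-1}\int_{-\infty}^{L/2}\frac{u^{E-1}}{(E-1)!}\,e^{hu}\,du .$$
Now $\beta^3V^2=2^h\omega_{h-1}^2/\vol(T^1M)$, and $m_3/(E-1)!=1/(12^gg!\,(3g-2)!)$ by \eqref{eq:mass}. So this polynomial is $A_g\big(L^{E-1}-\frac{2(E-1)}hL^{E-2}+\cdots\big)$, as claimed.

Suppose now that there is a cuspidal axis, and return to the polynomials of Section \ref{sec:main}. The coefficient of $L^{E-1}$ in $P_R$ is a sum over the exact types with $E$ unfrozen letters. Each contributes $\int W_\st\,d\nu$ times a positive constant which depends only on the kinds of its letters. By Lemma \ref{lem:unfold}, the types without cusp letters contribute $A_g+o(1)$. We must bound the rest from below, uniformly in $R$.

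Choose $p\in\Gamma_j$ whose linear part $\bar p$ fixes no non-zero vector. Then $\sum_{k<N_j}\bar p^k=0$, so $\Lambda_j\subset(1-\bar p)\Lambda_j^0$. It follows that $\lambda p^{\pm1}$ is conjugate to $p^{\pm1}$ for all $\lambda\in\Lambda_j$. Take a fat graph of genus $g-1$ with connected boundary, with two leaves and all other vertices trivalent. It has $6g-5$ edges. In its boundary word insert $\lambda_1p$ at one leaf and $\lambda_2p^{-1}$ at the other, where $\lambda_1,\lambda_2$ are cusp letters. The resulting word $\sigma_0$ is a $g$-template: to get a diagram, replace the disks at the two leaves by one annulus. It is reduced and has $E$ letters, so it is exact.

Consider a move between ideal assignments of cost at most $R$, of words obtained from $\sigma_0$ by moves. We claim that it has size $O(R)$. At trivalent vertices we have seen this already. At a leaf the word reads $xc\lambda c'x^{-1}$, and $c^{-1}x^-$ is at visual distance at least $e^{-O(R)}$ from $\zeta_j$. If the move sends $\lambda$ to $a\lambda b$, the same holds for $ac^{-1}x^-$. As $a$ is a Euclidean isometry of $\BS\setminus\{\zeta_j\}$, we get $|a|=O(R)$. The coefficients before and after the move have length at most $R$, so the other elements at this leaf have length $O(R)$ too. This proves the claim.

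For large $K_0$ it follows that $Z_\st$ is the sum over all refinements, so it is invariant under these moves. Fix a set $U$ of directions for $\sigma_0$, independent of $R$, with bounded cost and $\nu(U)>0$. On $U$ we have $Z_\st\ge1$. By the claim, applied with bounded $R$, the images $\phi(U)$ under the refinements of $\sigma_0$ have bounded overlap. The integrals of the weights over these images add up to $\nu(U)$. So the types obtained from $\sigma_0$ contribute at least a fixed positive amount.\qed

\section{Comments}\label{sec:comments}

\subsection*{How large is $\delta$?}
The exponent we obtain depends on $g$ and on the saving in \eqref{eq:GN}. It is very small, because the proof passes through about $6g$ scales. We do not know the optimal exponent, and our estimates are not uniform in $g$.

\subsection*{What about the other coefficients?}
Section \ref{sec:main} expresses all coefficients of $P$ as exponentially convergent limits, but we have evaluated only those in Theorem \ref{thm:coeff}. By \eqref{eq:euler}, the third coefficient already involves diagrams with an annulus in the complement of the bands. We therefore expect it to depend on more than the volume of $M$.

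\subsection*{And other spaces?}
We used constant curvature in \eqref{eq:GN}, in the matrix approximation \eqref{eq:replace}, in Lemma \ref{lem:central}, and in the treatment of cusps. We do not settle the question of \cite{CCN} for variable negative curvature or for word metrics.

\begin{thebibliography}{99}
\bibitem{BV} R. Bacher and A. Vdovina, \emph{Counting 1-vertex triangulations of oriented surfaces}, Discrete Math. 246 (2002).
\bibitem{BG} J. Barge and \'E. Ghys, \emph{Surfaces et cohomologie born\'ee}, Invent. Math. 92 (1988).
\bibitem{CCN} R. Chakraborty, I. Choi and B. Nag, \emph{Counting elements and conjugacy classes of fixed genus in hyperbolic groups}, arXiv:2611.25330.
\bibitem{Cu} M. Culler, \emph{Using surfaces to solve equations in free groups}, Topology 20 (1981).
\bibitem{DL} N.-T. Dang and J. Li, \emph{Equidistribution and counting of periodic flat tori}, arXiv:2202.08323.
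\bibitem{DF} A. Duncan and S. Fulthorp, \emph{Orientable and non-orientable genus $n$ Wicks forms over hyperbolic groups}, arXiv:1509.01308.
\bibitem{ES} V. Erlandsson and J. Souto, \emph{Counting geodesics of given commutator length}, arXiv:2304.10274.
\bibitem{GN} A. Gorodnik and A. Nevo, \emph{Counting lattice points}, J. Reine Angew. Math. 663 (2012); arXiv:0903.1515.
\bibitem{Hu} H. Huber, \emph{Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen}, Math. Ann. 138 (1959).
\bibitem{KS} A. Katsuda and T. Sunada, \emph{Homology and closed geodesics in a compact Riemann surface}, Amer. J. Math. 110 (1988).
\bibitem{Ol} A. Yu. Ol'shanskii, \emph{Diagrams of homomorphisms of surface groups}, Siberian Math. J. 30 (1989).
\bibitem{Pa} P. S. Park, \emph{Conjugacy growth of commutators}, arXiv:1802.09507.
\bibitem{PP} J. Parkkonen and F. Paulin, \emph{Divergent geodesics and ambiguous closed geodesics}, arXiv:2409.18251.
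\bibitem{PS} R. Phillips and P. Sarnak, \emph{Geodesics in homology classes}, Duke Math. J. 55 (1987).
\bibitem{Sa} P. Sarnak, \emph{Reciprocal geodesics}, in Analytic Number Theory, Clay Math. Proc. 7 (2007).
\bibitem{Wi} M. J. Wicks, \emph{Commutators in free products}, J. London Math. Soc. 37 (1962).
\end{thebibliography}

\end{document}
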